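\documentclass{article}

\usepackage[utf8]{inputenc}
\usepackage[margin=1in]{geometry}
\usepackage{amsthm, amsfonts, amsmath, amssymb}

\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\A}{\mathcal A}
\newcommand{\ZZ}{\mathcal Z}
\renewcommand{\Re}{\mathop{\mathrm{Re}}\nolimits}
\renewcommand{\Im}{\mathop{\mathrm{Im}}\nolimits}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{claim}[theorem]{Claim}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\title{Stability of Closed Kida Vortex Filaments}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Kida filaments are the space curves that keep their shape under the vortex
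filament equation. The closed ones realize all torus knots. We prove that a
closed Kida filament is stable if and only if either its projection along the
axis of rotation is a convex curve or it is Euler's figure-eight. The criterion
is the same for spectral and for nonlinear stability. In particular, every
knotted Kida filament is unstable.
\end{abstract}

\section{Introduction}

We determine which closed curves move stably and without change of shape under
the \emph{vortex filament equation}
\begin{equation}\label{eq:vfe}
\gamma_t=\gamma_s\times\gamma_{ss},\qquad |\gamma_s|=1,\qquad s\in\R/L\Z.
\end{equation}
This equation, also called the binormal flow or the localized induction
approximation, is the standard model of a thin vortex in an ideal fluid. A curve
keeps its shape under~\eqref{eq:vfe} exactly when
\begin{equation}\label{eq:kida}
\gamma'\times\gamma''=c\,\gamma'+v+\omega\times\gamma
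\end{equation}
for some $c\in\R$ and $v,\omega\in\R^3$. Such curves were described by
Kida~\cite{Kid81} and are called \emph{Kida filaments}. They are also the
centerlines of Kirchhoff elastic rods~\cite{LS96}. Ivey and Singer~\cite{IS99}
showed that the closed ones form countably many one-parameter families, each
joining two covers of a circle, and that every torus knot occurs among them.

The question of whether such vortices are stable goes back to
Kelvin~\cite{Kel75}, who expected vortex torus knots to move steadily and stably.
For equation~\eqref{eq:vfe} it was taken up by Kida~\cite{Kid82}. It is classical
that the circle is stable and its multiple covers are not. For $(p,q)$ torus
knots of small amplitude, a perturbative computation of Ricca~\cite{Ric93}
predicted linear stability when $p<q$. Calini and Ivey~\cite{CI11} found instead
that these knots are generically unstable. (They also found neutrally stable
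examples with $p>q$, a range in which no Kida filaments bifurcate from the
circle.) Calini, Keith and Lafortune~\cite{CKL11} related the linearization
of~\eqref{eq:vfe} to that of the cubic Schr\"odinger equation. They determined
the linear stability of the filaments with cnoidal potentials, which are the
members of constant torsion of the above families; see also~\cite{IL18}. For the
Schr\"odinger equation itself, Deconinck and Segal~\cite{DS17} described the
stability spectrum of the elliptic solutions. Deconinck and Upsal~\cite{DU20}
characterized their subharmonic spectral stability through an elliptic integral
and proved that it implies orbital stability. To our knowledge, the stable closed
Kida filaments have not been classified.

If $\gamma$ is closed and does not cover a circle, then $c,v,\omega$ are unique
and $\omega\ne0$. We call the orthogonal projection of $\gamma$ to
$\omega^\bot$ the \emph{shadow} of $\gamma$. The shadow is \emph{convex} if it
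is a regular simple closed curve bounding a convex domain. Let $\Ind\gamma$ be
the number of unstable eigenvalues of the linearized equation. Precise
definitions are in section~\ref{sec:notdef}.

\begin{theorem}\label{th:main}
Let $\gamma$ be a closed Kida filament that does not cover a circle. The
following conditions are equivalent.
\begin{itemize}
\item[(a)] The shadow of $\gamma$ is convex, or $\gamma$ is Euler's planar
figure-eight elastica traversed once.
\item[(b)] $\gamma$ is spectrally stable, that is, $\Ind\gamma=0$.
\item[(c)] $\gamma$ is orbitally stable in $H^2$.
\end{itemize}
If they fail, then some smooth solution of~\eqref{eq:vfe} tends to the shape of
$\gamma$ as $t\to\pm\infty$ and has a different shape at $t=0$.
\end{theorem}

We allow $\gamma$ to have self-intersections and to be multiply covered. A curve
with a convex shadow is a graph over it, so it is unknotted. Hence Kelvin's
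question has a negative answer in this model.

\begin{corollary}
Every knotted closed Kida filament is spectrally and orbitally unstable.
\end{corollary}

The proof goes as follows. The curvature of $\gamma$ has $n$ periods, and the
corresponding arcs differ by a rotation. Separation of variables with the Lax
pair reduces the eigenvalue problem to a problem on one arc, with boundary
conditions twisted by this rotation and by a root of unity. The non-real values
of the spectral parameter that can occur lie on two curves in the upper
half-plane and on their conjugates. These curves have lengths
$\alpha\geqslant\beta$ in a natural flat metric, and stability turns out to be
equivalent to $\alpha\leqslant\pi/n$. The framework here is known. Squared
eigenfunctions are used in~\cite{CKL11,DS17,DU20}, the Floquet spectra of Kida
filaments are studied in~\cite{CI05}, and the link between non-real double points
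and homoclinic orbits goes back to~\cite{EFM90}. We prove the statements we need
directly for curves.

The main new step is to express $\alpha$ through the precession of the tangent
vector. At one value of the spectral parameter this precession is the turning of
the shadow. At another it is the precession of a spherical pendulum, and
Puiseux's classical inequality tells us which of the two curves is longer. A sign
identity then shows that the longer curve cannot produce purely imaginary
eigenvalues. Nonlinear stability follows from a compactness argument, and
nonlinear instability from a B\"acklund transformation.

Sections~\ref{sec:notdef} and~\ref{sec:top} contain the definitions and a
description of Kida filaments by the Lagrange top. We study the monodromy over
one period in section~\ref{sec:mon} and find the unstable eigenvalues in
section~\ref{sec:sep}. The two curves are introduced in section~\ref{sec:arcs}
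and related to the shadow in section~\ref{sec:shadow}. Sections~\ref{sec:stable}
and~\ref{sec:unstable} treat the stable and the unstable case. We end with a
discussion in Remark~\ref{rem:disc}.

\section{Preliminaries}

\subsection{Notation and definitions}\label{sec:notdef}

The dot and cross products are extended bilinearly to $\C^3$, and
$|X|^2=X\cdot\overline X$. We identify $\C^3$ with $\mathfrak{sl}_2(\C)$ so that
$\R^3=\mathfrak{su}(2)$ and
$$
X\times Y=[X,Y],\qquad X^2=-\tfrac14\,X\cdot X.
$$
The open upper half-plane is denoted by $\HH$.

Let $T=\gamma_s$. For a solution of~\eqref{eq:vfe} we have $T_t=T\times T_{ss}$,
which is the compatibility condition of the Lax pair
\begin{equation}\label{eq:lax}
\psi_s=U\psi,\quad \psi_t=V\psi,\qquad
U=\lambda T,\quad V=\lambda\,T\times T_s-\lambda^2T.
\end{equation}
Let $\Psi(s,\lambda)$ solve $\Psi_s=\lambda T\Psi$, $\Psi(0,\lambda)=1$. The flow
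preserves $\tr\Psi(L,\lambda)$ for every $\lambda$. It also preserves the bending
energy $\int_0^L|T_s|^2ds$.

A Kida filament gives the solution $g_t\gamma(s+ct)$, where $g_t$ is the group of
Euclidean motions generated by the field $x\mapsto v+\omega\times x$.
Substituting $g_t(\gamma+\varepsilon\xi)(s+ct,t)$ into~\eqref{eq:vfe}, we get the
linearized equation
$$
\xi_t=\A\xi:=T\times\xi''+\xi'\times T'-c\,\xi'-\omega\times\xi,\qquad
T\cdot\xi'=0.
$$
A number $\sigma$ is an \emph{eigenvalue} if $\A\xi=\sigma\xi$ for some nonzero
$L$-periodic $\xi\colon\R\to\C^3$ with $T\cdot\xi'=0$. We define $\Ind\gamma$ as
the sum of the dimensions of the eigenspaces with $\Re\sigma>0$.

The distance between the shapes of two closed curves of length $L$ is
$$
\dist(\tilde\gamma,\gamma)=\min_{R\in SO(3),\ s_0\in\R/L\Z}
\|\tilde\gamma'-R\gamma'(\cdot+s_0)\|_{H^1}.
$$
We call $\gamma$ \emph{orbitally stable in $H^2$} if for every $\varepsilon>0$
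there is $\delta>0$ such that every smooth solution $\tilde\gamma$
of~\eqref{eq:vfe} with $\dist(\tilde\gamma(\cdot,0),\gamma)<\delta$ satisfies
$\dist(\tilde\gamma(\cdot,t),\gamma)<\varepsilon$ for all $t$.

\subsection{Kida filaments and the Lagrange top}\label{sec:top}

Put $M=v+\omega\times\gamma$. Then~\eqref{eq:kida} gives the equations of the
Lagrange top,
\begin{equation}\label{eq:top}
T'=M\times T,\qquad M'=\omega\times T,\qquad \omega'=0,\qquad |T|=1.
\end{equation}
The three differential equations are equivalent to
\begin{equation}\label{eq:K}
K'=\lambda T\times K,\qquad\text{where}\quad K=-\lambda^2T+\lambda M-\omega.
\end{equation}
In particular, the quartic polynomial $P(\lambda)=K\cdot K$ does not depend on
$s$. For any solution of~\eqref{eq:top} we write
$$
c=-T\cdot M,\quad N=T\times T'=M+cT,\quad \kappa=|N|,\quad
u=\omega\cdot T,\quad w=\omega\cdot N,\quad q=\lambda^2+c\lambda.
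$$
Then $K=-qT+\lambda N-\omega$, and therefore
\begin{equation}\label{eq:P}
P=q^2+eq-j\lambda+|\omega|^2,\qquad e=\kappa^2+2u,\qquad j=2w+c\kappa^2.
\end{equation}
Thus $c,e,j$ are constants, and all scalar products of $T,M,\omega$ are affine
functions of $u$. We have
\begin{equation}\label{eq:TK}
T\cdot K=-q-u,\qquad
N\cdot K=\lambda\kappa^2-w=\Bigl(\lambda+\frac c2\Bigr)\kappa^2-\frac j2.
\end{equation}
Since $u'=\det(N,T,\omega)$, its square is the Gram determinant of $T,N,K$. So
for every $\lambda$
\begin{equation}\label{eq:F}
u'^2=F(u):=\kappa^2\bigl(P-(q+u)^2\bigr)-(N\cdot K)^2=2u^3-(e+c^2)u^2+\dots
\end{equation}
The cubic $F$ depends only on $P$. Differentiating $u$ twice
with~\eqref{eq:top} gives $u''=F'(u)/2$.

As $P\geqslant0$ on $\R$, its roots are
$\lambda_1,\overline\lambda_1,\lambda_2,\overline\lambda_2$ with
$\lambda_k=x_k+iy_k$ and $y_k\geqslant0$. Comparing coefficients, we find
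\begin{equation}\label{eq:roots}
c=-x_1-x_2,\qquad e+c^2=|\lambda_1|^2+|\lambda_2|^2+4x_1x_2,\qquad
j=(x_2-x_1)(y_1^2-y_2^2).
\end{equation}

\begin{proposition}\label{pr:top}
(i) At a critical point of $u$, the triple $(T,M,\omega)$ can be rotated into one
of the following two triples in a plane $\C\subset\R^3$:
\begin{equation}\label{eq:triples}
(1,\ \lambda_1+\lambda_2,\ \lambda_1\lambda_2),\qquad
(1,\ \lambda_1+\overline\lambda_2,\ \lambda_1\overline\lambda_2).
\end{equation}
The corresponding values of $u$ are $u_1=x_1x_2-y_1y_2$ and $u_2=x_1x_2+y_1y_2$.

(ii) Let $\lambda_1,\lambda_2\in\HH$ be distinct. Then
$F=2(u-u_1)(u-u_2)(u-u_3)$ with $u_3=u_2+\frac12|\lambda_1-\lambda_2|^2$. Along
the solution starting at the first triple, $u$ oscillates periodically between
$u_1$ and $u_2$. Every periodic solution of~\eqref{eq:top} with the same $P$
differs from this one by a rotation and a shift of $s$.

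(iii) For a closed Kida filament that does not cover a circle, we have
$y_1y_2>0$ and $x_1x_2<0$.
\end{proposition}

\begin{proof}
(i) If $u'=0$, then $T,M,\omega$ lie in a plane. Identify it with $\C$ so that
$T=1$. For real $\lambda$ we then have $K=-(\lambda-z_1)(\lambda-z_2)$, where
$z_1+z_2=M$ and $z_1z_2=\omega$. Since $|K|^2=P$ on $\R$, we may number the $z_k$
so that $z_k\in\{\lambda_k,\overline\lambda_k\}$. The rotation by $\pi$ about $T$
conjugates both $z_k$, so we may assume $z_1=\lambda_1$.

(ii) Both triples have the polynomial $P$ and are planar, so $u_1<u_2$ are roots
of $F$. The sum of the roots is $(e+c^2)/2$, which gives $u_3$
by~\eqref{eq:roots}. The roots are simple, so $u$ oscillates as claimed, and by
(i) the solution passes through rotated copies of both triples. On any periodic
solution $u$ has a critical point. The last statement now follows from (i) and
uniqueness for~\eqref{eq:top}.

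(iii) As $\gamma$ is closed, the mean of $u$ is zero. Suppose $u\equiv0$. If
$\omega\ne0$, then $\gamma$ is planar with constant curvature. If $\omega=0$,
then $T$ rotates uniformly about the constant vector $M$. In both cases $\gamma$
covers a circle. Hence $u$ has two different critical values, so $y_1y_2>0$ and
both triples occur. If $\lambda_1=\lambda_2$, the second triple is an equilibrium
of~\eqref{eq:top}, which is impossible. Thus (ii) applies. The mean of $u$ is
taken with respect to $du/\sqrt{F}$ on $[u_1,u_2]$. This is a symmetric measure
multiplied by the increasing function $(u_3-u)^{-1/2}$. Therefore
$0>(u_1+u_2)/2=x_1x_2$.
\end{proof}

\section{Proof of Theorem~\ref{th:main}}

From now on $\gamma$ is as in Theorem~\ref{th:main}, and the roots are numbered
so that $x_1<0<x_2$. Replacing $\gamma$ by $-\gamma$ reverses time
in~\eqref{eq:vfe} and replaces $P(\lambda)$ by $P(-\lambda)$. This changes the
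signs of $c$ and $j$. It does not affect the statement of the theorem, because
the eigenvalues outside $i\R$ come in pairs $\pm\sigma$
(Proposition~\ref{pr:sep}, which does not use the normalization below). So we
assume that
\begin{equation}\label{eq:norm}
j\geqslant0,\qquad\text{and}\qquad c\leqslant0\ \text{ if }j=0.
\end{equation}

\subsection{Monodromy over one period}\label{sec:mon}

Consider any solution of~\eqref{eq:top} as in Proposition~\ref{pr:top}(ii) with
$x_1\ne x_2$. Let $\ell$ be the least period of $u$ and $\bar u$ its mean. Where
$u'\neq0$, the vectors $T,M,\omega$ are independent. By~\eqref{eq:K} it follows
that $K\ne0$ for all $s$ and $\lambda$. The Gram matrix and the determinant of
$T,M,\omega$ are $\ell$-periodic. Hence there is $\rho\in SU(2)$ with
$K(s+\ell)=\rho K(s)\rho^{-1}$. Put
$$
\Phi(\lambda)=\rho^{-1}\Psi(\ell,\lambda),\qquad
\cos\theta(\lambda)=\tfrac12\tr\Phi(\lambda).
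$$
The function $\cos\theta$ is entire. For real $\lambda$ we have $\Phi\in SU(2)$,
so $\theta$ is real.

\begin{proposition}\label{pr:mon}
(i) At the roots of $P$ we have $\theta\in\pi\Z$. Away from them,
$$
d\theta=\pm\frac\ell2\,\frac{q+\bar u}{\sqrt P}\,d\lambda.
$$

(ii) The integral of $d\theta$ along a simple arc in $\HH$ from $\lambda_1$ to
$\lambda_2$ equals $\pm\pi$.

(iii) For the closed filament $\gamma$ we have $\bar u=0$, $L=n\ell$ with
$n\in\mathbb N$, and
$$
\Psi(L,\lambda)=\pm\Phi^n=\pm\bigl(\cos n\theta+f(\lambda)K(0)\bigr),\qquad
f^2P=4\sin^2n\theta,
$$
where $f$ is entire and real on $\R$. Moreover, $\theta(0)\in\frac\pi n\Z$.
\end{proposition}

\begin{proof}
(i) By~\eqref{eq:K} we have $K(s)=\Psi K(0)\Psi^{-1}$, so $\Phi$ commutes with
$K(0)\neq0$. Hence $\Phi=\cos\theta+gK(0)$ with $g$ entire, and $\det\Phi=1$
gives $g^2P=4\sin^2\theta$. This proves the first claim. Away from the roots we
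can write $\Phi=\exp(2\theta K(0)/\sqrt P)$. Taking the scalar product of
$$
\Phi^{-1}\partial_\lambda\Phi=\int_0^\ell\Psi^{-1}T\Psi\,ds
$$
with $K(0)$, we get
$2\sqrt P\,\partial_\lambda\theta=\int_0^\ell T\cdot K\,ds=-\ell(q+\bar u)$.

(ii) Twice the integral equals the integral over a loop in $\HH$ around the arc.
So up to sign it does not depend on the arc, and we take the straight segment. By
(i) the integral lies in $\pi\Z$. It depends continuously on
$\lambda_1,\lambda_2$, so we may compute it by letting $y_2\to0$. In this limit
$\bar u=x_1x_2+O(y_2)$ and $\ell\to2\pi/|\lambda_1-x_2|$. Thus
$q+\bar u=(\lambda-x_1)(\lambda-x_2)+O(y_2)$, and by dominated convergence the
integral tends to
$$
\pm\frac{\pi}{|\lambda_1-x_2|}\int_{\lambda_1}^{x_2}
\frac{(\lambda-x_1)\,d\lambda}{\sqrt{(\lambda-x_1)^2+y_1^2}}=\pm\pi.
$$

(iii) We have $\Psi(s+\ell)=\rho\Psi(s)\Phi$, and $\rho^n=\pm1$ since $K$ is
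$L$-periodic. So $\Psi(L)=\pm\Phi^n$, and we argue as in (i). The last claim
follows from $\Psi(L,0)=1$.
\end{proof}

\subsection{Separation of variables}\label{sec:sep}

The unstable eigenvalues are described by the set
$$
\ZZ=\{\lambda\in\C\setminus\R\mid P(\lambda)\ne0,\ \sin n\theta(\lambda)=0\}.
$$

\begin{proposition}\label{pr:sep}
Let $\sigma\notin i\R$. The dimension of the $\sigma$-eigenspace equals the
number of $\lambda\in\ZZ$ such that $P(\lambda)=-\sigma^2$.
\end{proposition}

\begin{proof}
If $Y'=\lambda T\times Y$, then $T\cdot Y'=0$, and a direct computation gives
\begin{equation}\label{eq:AY}
\A Y=(\lambda N-\lambda^2T)\times Y-c\lambda T\times Y-\omega\times Y=K\times Y.
\end{equation}
We have to show that this accounts for all solutions, even if $P+\sigma^2$ has
multiple roots.

Let $\mathcal S$ be the space of solutions of $\A\xi=\sigma\xi$, $T\cdot\xi'=0$
on $\R$. These equations express $\xi''$ through $\xi$ and $\xi'$. They also
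impose the two independent conditions $T\cdot\xi'=0$ and
$T\cdot(\xi'\times T'-\omega\times\xi)=\sigma T\cdot\xi$ on the initial data.
Hence $\dim\mathcal S\leqslant4$.

Introduce an auxiliary variable $z$. Let $\mathcal W$ be the space of functions
$y(s,z)$ that are exponential polynomials in $z$ and satisfy
\begin{equation}\label{eq:W}
y_s=T\times y_z,\qquad -T\times y_{zz}+M\times y_z-\omega\times y=\sigma y.
\end{equation}
For fixed $s$, the second equation is a system with constant coefficients. Its
characteristic determinant is $-\sigma(\sigma^2+P(\lambda))$, so its solution
space has dimension four. By~\eqref{eq:K} and the Jacobi identity, the first
equation preserves the second. Thus $\dim\mathcal W=4$. Formula~\eqref{eq:AY},
with $\partial_z$ in place of $\lambda$, shows that $y\mapsto y(\cdot,0)$ maps
$\mathcal W$ to $\mathcal S$.

This map is injective. Indeed, put $y_k=\partial_z^ky(\cdot,0)$ and suppose
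$y_0\equiv0$. The first equation in~\eqref{eq:W} gives $y_1=aT$ for a function
$a(s)$. It then gives $T\times y_2=aT'$, so $T'\cdot y_2=0$. Differentiate the
second equation in $z$ and take the scalar product with $T$. We get
$\sigma a=-T'\cdot y_2=0$. So $y_1\equiv0$. Since $y_z\in\mathcal W$, induction
shows that all $y_k$ vanish, and $y=0$.

The map is therefore an isomorphism. It commutes with the shift by $L$, so it
identifies the $\sigma$-eigenspace with the subspace
$\mathcal W_0\subset\mathcal W$ of functions that are $L$-periodic in $s$. The
operator $\partial_z$ acts on $\mathcal W_0$. Its eigenvectors in $\mathcal W$
are $e^{\lambda z}Y(s)$, where
$$
Y'=\lambda T\times Y,\qquad K\times Y=\sigma Y,\qquad P(\lambda)=-\sigma^2.
$$
Each such $\lambda$ is non-real, because $P\geqslant0$ on $\R$, and determines
$Y$ up to a factor. By Proposition~\ref{pr:mon}(iii) we have
$Y(L)=e^{\pm2in\theta}Y(0)$. So $Y$ is periodic exactly when $\lambda\in\ZZ$.

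It remains to exclude a Jordan block of $\partial_z$ in $\mathcal W_0$. Such a
block gives a periodic $Y_1$ with $Y_1'=\lambda T\times Y_1+T\times Y$. Let
$Y^*$ be the periodic solution with the same $\lambda$ and with $-\sigma$ in
place of $\sigma$. Then $(Y_1\cdot Y^*)'=T\cdot(Y\times Y^*)$, and $Y\times Y^*$
is a nonzero constant multiple of $K$. Integration gives
$0=\int_0^LT\cdot K\,ds=-L\lambda(\lambda+c)$, which is impossible for non-real
$\lambda$.
\end{proof}

\subsection{Two spectral arcs}\label{sec:arcs}

The set $\ZZ$ is symmetric about $\R$ and lies in
$\Sigma=\{\lambda\mid\Im\theta(\lambda)=0\}$. Put
$$
b_1=\min(0,-c),\qquad b_2=\max(0,-c),\qquad \lambda_*=-c/2.
$$
By~\eqref{eq:roots} we have $x_1<\lambda_*<x_2$.

\begin{proposition}\label{pr:arcs}
The set $\Sigma\cap\HH$ consists of two simple arcs $\Gamma_1$ and $\Gamma_2$,
where $\Gamma_k$ joins $\lambda_k$ to $b_k$. We have $\Re\lambda<\lambda_*$ on
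$\Gamma_1$ and $\Re\lambda>\lambda_*$ on $\Gamma_2$. The positive numbers
$\alpha=\int_{\Gamma_1}|d\theta|$ and $\beta=\int_{\Gamma_2}|d\theta|$ satisfy
\begin{equation}\label{eq:sum}
\alpha+\int_{b_1}^{b_2}|d\theta|+\beta=\pi,
\end{equation}
and a branch of $\theta$ is monotone along the path
$\Gamma_1\cup[b_1,b_2]\cup\Gamma_2$.
\end{proposition}

\begin{proof}
We read off the local structure of $\Sigma\supset\R$ from
$d\theta=\pm\frac\ell2\lambda(\lambda+c)P^{-1/2}d\lambda$. One arc of $\Sigma$
ends at each root of $P$. One arc leaves $\R$ into $\HH$ at each of the points
$0$ and $-c$; if $c=0$, two arcs leave at $0$. At all other points $\Sigma$ is a
smooth curve. Near infinity~\eqref{eq:P} gives a single-valued branch
\begin{equation}\label{eq:asymp}
\theta=\frac\ell2\lambda+\theta_\infty+O(\lambda^{-1})
\end{equation}
with real Laurent coefficients, so there $\Sigma$ coincides with $\R$.

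The function $|\Im\theta|$ is continuous on $\C$, and it is positive and harmonic
off $\Sigma$. By the maximum principle, $\C\setminus\Sigma$ has no bounded
components. Hence $\Sigma\cap\HH$ contains neither a closed curve nor an arc with
both ends on $\R$. So it consists of two arcs, each joining a root of $P$ to
$\R$.

Let $d=x_2-x_1>0$. On the ray $\lambda=\lambda_*+i\eta$, $\eta>0$, we have
$q=-\eta^2-c^2/4<0$ and
$$
P=\bigl((i\eta+d/2)^2+y_1^2\bigr)\bigl((i\eta-d/2)^2+y_2^2\bigr).
$$
The first factor lies in $\HH$ and the second in the lower half-plane. So
$|\arg P|<\pi$, and $P^{-1/2}$ has a continuous branch with positive real part.
Therefore $\Im\theta$ is strictly monotone along the ray, and the ray misses
$\Sigma$. This gives the position of the arcs.

The domain $\Omega=\HH\setminus(\Gamma_1\cup\Gamma_2)$ is simply connected and
carries a branch of $\theta$ with $\Im\theta>0$. This branch is real on the
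boundary, so it increases along the positively oriented boundary. The path in the
statement is a part of this boundary. Pushing it slightly into $\Omega$ and
applying Proposition~\ref{pr:mon}(ii), we get~\eqref{eq:sum}.
\end{proof}

Since $\theta(\lambda_k)\in\pi\Z$, we obtain
\begin{equation}\label{eq:count}
\#(\ZZ\cap\Gamma_1)=\Bigl\lceil\frac{n\alpha}\pi\Bigr\rceil-1,\qquad
\#(\ZZ\cap\Gamma_2)=\Bigl\lceil\frac{n\beta}\pi\Bigr\rceil-1.
\end{equation}
Since $\theta(0)\in\frac\pi n\Z$, we also have
\begin{equation}\label{eq:quant}
\alpha\in\tfrac\pi n\mathbb N\ \text{ if }c\leqslant0,\qquad
\beta\in\tfrac\pi n\mathbb N\ \text{ if }c\geqslant0.
\end{equation}

A point of $\ZZ$ at which $P$ is real and positive gives no unstable eigenvalue.
Such points do not occur on $\Gamma_1$.

\begin{proposition}\label{pr:sign}
If $\lambda\in\Gamma_1$, then $P(\lambda)\notin(0,+\infty)$.
\end{proposition}

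\begin{proof}
Write $\lambda=\lambda_*+x+i\eta$ with $x<0<\eta$, and suppose $P(\lambda)=r^2$
with $r>0$. Let $K=A+iB$ with $A,B$ real. We have $\Im q=2x\eta$, so
by~\eqref{eq:P} the condition $\Im P=0$ reads $2x(2\Re q+e)=j$.
By~\eqref{eq:TK} and~\eqref{eq:norm},
\begin{equation}\label{eq:TA}
T\cdot A=-\Re q-u=\frac{\kappa^2}2-\frac j{4x}\geqslant\frac{\kappa^2}2.
\end{equation}

Let $Y\ne0$ satisfy $Y'=\lambda T\times Y$ and $K\times Y=-irY$. Since
$\theta(\lambda)$ is real, $|Y|$ is $\ell$-periodic. We have
$Y\cdot Y=K\cdot Y=0$. So $Y$ is a complex multiple of $e_1+ie_2$ for an
orthonormal pair $e_1,e_2$. Put $\nu=e_1\times e_2$. After rotating the pair in
its plane we have $K=r\nu+a(e_1+ie_2)$ with $a$ real. It follows that
$$
Y\times\overline Y=-i|Y|^2\nu,\qquad rA+A\times B=|A|^2\nu.
$$
From $K=-qT+\lambda N-\omega$ we get $T\cdot(A\times B)=-\eta u'$. Hence
$$
(\log|Y|)'=\eta\,T\cdot\nu=\eta\,\frac{r\,T\cdot A-\eta u'}{|A|^2}.
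$$
Here $|A|^2\geqslant r^2$ is a function of $u$, so the term with $u'$ integrates
to zero over a period. By~\eqref{eq:TA} the integral of the other term is
positive. This contradicts the periodicity of $|Y|$.
\end{proof}

Propositions~\ref{pr:sep} and~\ref{pr:sign} together with~\eqref{eq:count} give
\begin{equation}\label{eq:ind}
2\Bigl\lceil\frac{n\alpha}\pi\Bigr\rceil-2\leqslant\Ind\gamma\leqslant
2\Bigl\lceil\frac{n\alpha}\pi\Bigr\rceil+2\Bigl\lceil\frac{n\beta}\pi\Bigr\rceil-4.
\end{equation}

\subsection{Precession and the shadow}\label{sec:shadow}

We now compare $\alpha$ with $\beta$ and with $\pi/n$. Put
$$
D(\lambda,s)=(K\times T)\cdot(K\times T)=P-(q+u)^2
=\kappa^2\lambda^2-2w\lambda+|\omega|^2-u^2.
$$
This polynomial in $\lambda$ is nonnegative on $\R$. So if $\kappa(s)\ne0$, both
its roots have the real part
\begin{equation}\label{eq:reroot}
\frac w{\kappa^2}=\lambda_*+\frac j{2\kappa^2}.
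\end{equation}
If $\kappa(s)=0$, then $D=|\omega\times T|^2$ is a constant. It is nonzero, since
otherwise $(T,M,\omega)$ would be an equilibrium.

\begin{claim}\label{cl:prec}
Let $b\in[b_1,b_2]$. Suppose that $D(\lambda,s)\ne0$ for all $s$ and all
$\lambda\in\Gamma_1\cup[b_1,b]$. Then the function
$$
\Theta(\lambda)=\sqrt{P(\lambda)}\int_0^\ell\frac{N\cdot K}{D}\,ds
$$
satisfies $|\Theta(b)|=2\alpha+2\int_{b_1}^b|d\theta|$.
\end{claim}

\begin{proof}
Take a connected neighborhood of the path on which $D$ does not vanish. For real
$\lambda$ in it, consider the unit vector $X=\Psi^{-1}T\Psi$. We have
$X'=\Psi^{-1}T'\Psi$. So the azimuth of $X$ about the fixed vector $K(0)$ changes
at the rate $\sqrt P\,(N\cdot K)/D$. On the other hand,
$X(\ell)=\Phi^{-1}X(0)\Phi$ is obtained from $X(0)$ by the rotation through
$\pm2\theta$ about $K(0)$. Hence $\cos\Theta=\cos2\theta$. Both sides are
single-valued and holomorphic, so this holds in the whole neighborhood. Thus
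$d\Theta=\pm2\,d\theta$. It remains to use $\Theta(\lambda_1)=0$ and the
monotonicity in Proposition~\ref{pr:arcs}.
\end{proof}

\begin{proposition}\label{pr:compare}
If $j=0$, then $\alpha=\beta$. If $j>0$, then $\alpha>\beta$.
\end{proposition}

\begin{proof}
If $j=0$, the reflection $\lambda\mapsto-c-\overline\lambda$ conjugates $q$ and
$P$. So it preserves $|d\theta|$ and interchanges $\Gamma_1$ and $\Gamma_2$.

Let $j>0$. Denote by $I_1$ and $I_2$ the integrals of $|d\theta|$ over
$[b_1,\lambda_*]$ and $[\lambda_*,b_2]$. The polynomial $q$ is even about
$\lambda_*$, and $P(\lambda_*-x)>P(\lambda_*+x)$ for $x>0$ by~\eqref{eq:P}. Hence
$I_1\leqslant I_2$. In view of~\eqref{eq:sum}, it suffices to prove that
$\alpha+I_1>\pi/2$.

By~\eqref{eq:reroot}, Claim~\ref{cl:prec} applies with $b=\lambda_*$. So we need
$|\Theta(\lambda_*)|>\pi$. This is Puiseux's inequality for the spherical
pendulum, and we recall its proof. Put $a=\sqrt{P(\lambda_*)}$,
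$h=u-c^2/4$ and $u_0=c^2/4-a$. At $\lambda=\lambda_*$ we have $N\cdot K=-j/2$ and
$D=a^2-h^2>0$. In particular, $u-u_0=a+h>0$, and
$$
|\Theta(\lambda_*)|=\frac j4\int_0^\ell\Bigl(\frac1{a-h}+\frac1{a+h}\Bigr)ds
>\frac j2\int_{u_1}^{u_2}\frac{du}{(u-u_0)\sqrt{F(u)}}.
$$
Formula~\eqref{eq:F} with $\lambda=\lambda_*$ gives $F(u_0)=-j^2/4$. Therefore
the right-hand side equals
$$
\int_{u_1}^{u_2}\frac{\sqrt{(u_1-u_0)(u_2-u_0)}}{(u-u_0)\sqrt{(u-u_1)(u_2-u)}}
\cdot\sqrt{\frac{u_3-u_0}{u_3-u}}\,du.
$$
The first factor has integral $\pi$, and the second is greater than $1$.
\end{proof}

\begin{proposition}\label{pr:shadow}
Condition (a) of Theorem~\ref{th:main} holds if and only if
$\alpha\leqslant\pi/n$.
\end{proposition}

\begin{proof}
At $\lambda=0$ we have $\Psi=1$ and $K=-\omega$. So the shadow is regular exactly
when $D(0,s)\neq0$ for all $s$. In this case its signed curvature has the sign of
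$w$, and its tangent turns through the total angle $\pm n\Theta(0)$. Recall that
a regular closed plane curve is convex if and only if its curvature does not
change sign and its tangent turns through $\pm2\pi$. By~\eqref{eq:norm} there are
three cases.

\textit{Case $c<0$.} Here $b_1=0<\lambda_*$. By~\eqref{eq:reroot}, $D$ has no
zeros with $\Re\lambda<\lambda_*$. So the shadow is regular, and
$|\Theta(0)|=2\alpha$ by Claim~\ref{cl:prec}. Also
$2w=j-c\kappa^2\geqslant0$. Hence the shadow is convex if and only if
$\alpha=\pi/n$. By~\eqref{eq:quant} this is the same as $\alpha\leqslant\pi/n$.

\textit{Case $c\geqslant0$, $j>0$.} Here $\alpha>\beta\geqslant\pi/n$ by
Proposition~\ref{pr:compare} and~\eqref{eq:quant}. We show that the shadow is not
convex. Suppose it is. At the second triple in~\eqref{eq:triples} we have
$$
w=(y_1-y_2)(x_2y_1-x_1y_2)>0,
$$
since $y_1>y_2$ by~\eqref{eq:roots}. So $w\geqslant0$ everywhere.
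By~\eqref{eq:reroot}, $D$ has no zeros with $\Re\lambda<0$, and $D(0,s)\ne0$ by
regularity. Claim~\ref{cl:prec} with $b=b_2=0$ now gives
$n|\Theta(0)|\geqslant2n\alpha>2\pi$, a contradiction.

\textit{Case $c=j=0$.} Here $M=N$ is orthogonal to $T$ and $\omega$, so
$M\times M'=0$. As $M$ is analytic, it stays on a fixed line, and $\gamma$ lies
in a plane parallel to $\omega$. The shadow is then contained in a line, so it is
not convex. Equation~\eqref{eq:kida} says that the signed curvature is an affine
function of the position, so $\gamma$ is a closed planar elastica. By Euler's
classification (see~\cite{LS84}) it is the figure-eight, traversed $n/2$ times.
Conversely, the figure-eight has $c=j=0$. By~\eqref{eq:sum} we have
$\alpha=\beta=\pi/2$. So $\alpha\leqslant\pi/n$ exactly when $n=2$.
\end{proof}

\subsection{Case $\alpha\leqslant\pi/n$}\label{sec:stable}

In this case $\ZZ=\varnothing$ by~\eqref{eq:count} and
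Proposition~\ref{pr:compare}. We first show that the conserved trace determines
the shape of $\gamma$.

\begin{proposition}\label{pr:rigid}
Let $\alpha\leqslant\pi/n$. Let $\widetilde T\colon\R/L\Z\to\R^3$ be a continuous
unit vector field whose fundamental solution satisfies
$\tr\widetilde\Psi(L,\lambda)=\tr\Psi(L,\lambda)$ for all $\lambda$. Then
$\widetilde T$ differs from $T$ by a rotation and a shift of $s$.
\end{proposition}

\begin{proof}
The function $f$ from Proposition~\ref{pr:mon}(iii) has only real zeros. Indeed,
$\ZZ$ is empty. At a root of $P$ we have $q\ne0$, so $\sin^2n\theta$ has a simple
zero there by Proposition~\ref{pr:mon}(i), and $f\ne0$.

Let $Q(s,\lambda)$ be the traceless part of
$\widetilde\Psi(s+L,\lambda)\widetilde\Psi(s,\lambda)^{-1}$. It is $L$-periodic
in $s$ and entire in $\lambda$, and
$$
Q'=\lambda\widetilde T\times Q,\qquad
Q\cdot Q=4-\bigl(\tr\widetilde\Psi(L,\lambda)\bigr)^2=f^2P.
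$$
For real $\lambda$ the vector $Q$ is real, so $|Q|=|f|\sqrt P$. Hence $Q$
vanishes at each zero of $f$ at least to the same order, and $\widetilde K=Q/f$
is entire.

The Hermitian part of $\lambda\widetilde T$ has norm $|\Im\lambda|/2$, so
$|Q|\leqslant Ce^{L|\Im\lambda|/2}$. Consider the circles
$|L\lambda/2+n\theta_\infty|=(k+\frac12)\pi$ with $k\in\mathbb N$ large.
By~\eqref{eq:asymp} we have $|\sin n\theta|\geqslant C^{-1}e^{L|\Im\lambda|/2}$
on them. So $\widetilde K=O(|\lambda|^2)$ on these circles. Therefore
$\widetilde K$ is a polynomial in $\lambda$ of degree at most two. Its
coefficients are real, $L$-periodic and of class $C^1$.

We have $\widetilde K'=\lambda\widetilde T\times\widetilde K$ and
$\widetilde K\cdot\widetilde K=P$. Thus the leading coefficient of
$\widetilde K$ is a unit vector parallel to $\widetilde T$. Changing the sign of
$\widetilde K$ if necessary, we bring it to the form~\eqref{eq:K}. We obtain a
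periodic solution of~\eqref{eq:top} with the polynomial $P$, and
Proposition~\ref{pr:top}(ii) applies.
\end{proof}

\begin{proposition}\label{pr:stable}
If $\alpha\leqslant\pi/n$, then $\gamma$ is orbitally stable in $H^2$.
\end{proposition}

\begin{proof}
Otherwise there are solutions $\gamma_k$ and times $t_k$ such that
$\dist(\gamma_k(\cdot,0),\gamma)\to0$ and
$\dist(\gamma_k(\cdot,t_k),\gamma)\geqslant\varepsilon>0$. Let $T_k$ be the
tangent field of $\gamma_k(\cdot,t_k)$. Conservation of the bending energy gives
$\|T_k'\|_{L^2}\to\|T'\|_{L^2}$. So a subsequence of $T_k$ converges, weakly in
$H^1$ and uniformly, to a unit field $\widetilde T$.

The trace of the monodromy is conserved, invariant under rotations and shifts,
and continuous under uniform convergence of the tangent field. Hence
$\widetilde T$ has the same trace as $T$. By Proposition~\ref{pr:rigid}, it is a
rotated and shifted copy of $T$. In particular,
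$\|T_k'\|_{L^2}\to\|\widetilde T'\|_{L^2}$. So the convergence is strong in
$H^1$, which contradicts the choice of $t_k$.
\end{proof}

\subsection{Case $\alpha>\pi/n$}\label{sec:unstable}

Here we use the classical B\"acklund transformation of~\eqref{eq:vfe}
(see~\cite{CGS86}). We include the short verification.

\begin{proposition}\label{pr:unstable}
If $\alpha>\pi/n$, then there is a smooth $L$-periodic solution $\tilde\gamma$
of~\eqref{eq:vfe} such that $\dist(\tilde\gamma(\cdot,0),\gamma)>0$ and
$\dist(\tilde\gamma(\cdot,t),\gamma)\to0$ as $t\to\pm\infty$.
\end{proposition}

\begin{proof}
By~\eqref{eq:count} there is $\mu\in\ZZ\cap\Gamma_1$. Put $\eta=\Im\mu>0$. We
have $\Psi(L,\mu)=\pm1$, and $P(\mu)\notin[0,+\infty)$ by
Proposition~\ref{pr:sign}.

Consider the Lax pair~\eqref{eq:lax} of the solution $g_t\gamma(s+ct)$. At
$\lambda=\mu$ its nonzero solutions are
\begin{equation}\label{eq:psi}
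\psi(s,t)=e^{t\omega}\varphi(s+ct,t),\qquad
\varphi(s,t)=\Psi(s,\mu)\,e^{tK(0)}\varphi_0,\qquad
\varphi_0\in\C^2\setminus\{0\},
\end{equation}
where $K(0)$ is evaluated at $\mu$. Let $\Pi$ be the orthogonal projection onto
$\C\psi$. It is $L$-periodic in $s$, and $\Pi=\frac12+i\nu$ for a unit vector
$\nu\in\R^3$. Put
$$
G(\lambda)=1-\Pi+\frac{1-\lambda/\mu}{1-\lambda/\overline\mu}\,\Pi,\qquad
\widetilde U=G_sG^{-1}+GUG^{-1},\qquad
\widetilde V=G_tG^{-1}+GVG^{-1}.
$$
The matrix $G$ is unitary for real $\lambda$, and its determinant does not depend
on $s,t$. So $\widetilde U,\widetilde V\in\R^3$ for real $\lambda$.
Differentiating $G(\mu)\psi=0$, we see that $\widetilde U$ and $\widetilde V$
have no pole at $\mu$. By reality they have none at $\overline\mu$. Since
$G(0)=1$, it follows that
$$
\widetilde U=\lambda\widetilde T,\qquad
\widetilde V=\lambda W-\lambda^2\widetilde T,\qquad
\widetilde T=G(\infty)TG(\infty)^{-1}
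$$
for some real $W$. At infinity we have
$\widetilde V\cdot\widetilde V=V\cdot V+O(\lambda^2)$, so
$W\cdot\widetilde T=0$. The compatibility of $\widetilde U$ and $\widetilde V$
gives $\widetilde T_s=W\times\widetilde T$. Hence
$W=\widetilde T\times\widetilde T_s$. Differentiating the definitions of
$\widetilde U$ and $\widetilde V$ in $\lambda$ at $0$, we find that the closed
curve
$$
\tilde\gamma(s,t)=g_t\gamma(s+ct)-\frac{2\eta}{|\mu|^2}\,\nu(s,t)
$$
satisfies $\tilde\gamma_s=\widetilde T$ and $\tilde\gamma_t=W$. So it
solves~\eqref{eq:vfe}.

Next we choose $\varphi_0$. We have
$G=G(\infty)(1-2i\eta\Pi/\lambda+O(\lambda^{-2}))$. The constant term of
$\widetilde U$ at infinity vanishes, which gives
$G(\infty)^{-1}G(\infty)_s=-2\eta\,\nu\times T$. Therefore the curvature of
$\tilde\gamma$ is
$$
|\widetilde T_s|=\bigl|T_s+2\eta(\nu-(\nu\cdot T)T)\bigr|.
$$
At a given point $(s,0)$, the vector $\nu$ takes every value in the unit sphere
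as $\varphi_0$ varies. Make it equal to the principal normal at a point where
$\kappa$ is maximal. There the curvature of $\tilde\gamma(\cdot,0)$ is
$\max\kappa+2\eta$. Hence $\dist(\tilde\gamma(\cdot,0),\gamma)>0$.

Finally, the eigenvalues $\pm\frac i2\sqrt{P(\mu)}$ of $K(0)$ have nonzero real
parts. So as $t\to\pm\infty$, the line $\C\varphi(s,t)$ converges, with all
derivatives in $s$, to a line spanned by $\Psi(s,\mu)\varphi_\pm$, where
$\varphi_\pm$ is an eigenvector of $K(0)$. This is an eigenline of $K(s)$ at
$\lambda=\mu$. Let $G_\pm$ and $T_\pm$ be built from it in the same way as $G$
and $\widetilde T$. Then $K_\pm=G_\pm KG_\pm^{-1}$ has no pole at $\mu$, and so
none at $\overline\mu$. It is a real $L$-periodic quadratic polynomial with
leading coefficient $-T_\pm$, and
$$
K_\pm'=\lambda T_\pm\times K_\pm,\qquad K_\pm\cdot K_\pm=P.
$$
By Proposition~\ref{pr:top}(ii), $T_\pm$ is a rotated and shifted copy of $T$.
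By~\eqref{eq:psi}, $\widetilde T(\cdot,t)$ converges smoothly to $T_\pm$ up to
rotations and shifts. This proves the proposition.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:main}]
By Proposition~\ref{pr:shadow}, condition (a) is equivalent to
$\alpha\leqslant\pi/n$. Suppose this holds. Then $\beta\leqslant\pi/n$ by
Proposition~\ref{pr:compare}, so $\Ind\gamma=0$ by~\eqref{eq:ind}, and (c) holds
by Proposition~\ref{pr:stable}.

Suppose now that $\alpha>\pi/n$. Then $\Ind\gamma\geqslant2$ by~\eqref{eq:ind}.
Proposition~\ref{pr:unstable} provides the solution in the last statement of the
theorem. Starting this solution at large negative times, we see that (c) fails.
\end{proof}

\begin{remark}[Discussion]\label{rem:disc}
For every $n\geqslant2$, one of the families in~\cite{IS99} starts at the once
covered circle. Its members near the circle have convex shadows, so they are
stable. The proof of Proposition~\ref{pr:shadow} shows that along a continuous
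family with fixed $n$, stability can be lost only where $j=0$. The least
curvature of a Kida filament is $|y_1-y_2|$, and its torsion $\tau$ satisfies
$\kappa^2(2\tau+c)=-j$. So stability can be lost only when inflection points
appear. This happens at the filaments of constant torsion, which are the ones
treated in~\cite{CKL11}.

Proposition~\ref{pr:sep} determines all unstable eigenvalues. The upper bound
in~\eqref{eq:ind} is an equality unless $P$ is real and positive at one of the
finitely many points of $\ZZ\cap\Gamma_2$. We have not determined whether this
coincidence occurs for a closed filament. It does not affect
Theorem~\ref{th:main}, because $\Gamma_1$ contains a point of $\ZZ$ whenever
$\Gamma_2$ does.

All our results concern the model~\eqref{eq:vfe} and rely on its integrability.
We make no claim about the stability of knotted vortex tubes for the Euler or
Gross--Pitaevskii equations.
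\end{remark}

\end{document}
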